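# Nonlinear Bayesian inverse problems from a cold start: a sharp threshold at stability exponent 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a smooth nonlinear inverse problem with a Gaussian process prior and a conditional Hölder stability estimate of exponent η. We prove that if η > 1/2, the posterior can be sampled in polynomial time. No warm start, gradient stability hypothesis or special structure of the forward map is needed. Moreover, O(log log n) sparse Gaussian process regressions produce a variational posterior with the same contraction guarantee as the exact one. The threshold is sharp: for η ≤ 1/2, exponentially many forward evaluations can be necessary, and for η < 1/2 estimation is NP-hard even for quadratic maps. When the contraction rate is faster than $n^{-1/4}$, the full infinite-dimensional posterior merges in total variation with a computable sparse Gaussian process. Under mild undersmoothing, its credible balls are confidence sets in every continuous seminorm. We apply the results to the non-Abelian X-ray transform and to Darcy flow.

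## 1. Introduction

Randrianarisoa and Szabó [RS] proved that Titsias's inducing-variable approximation [T] attains minimax rates in linear inverse problems, for priors diagonal in the singular basis. They left open nonlinear problems, for which they suggested linearisation, and frequentist coverage. The nonlinear case raises a basic question: *does the stability that makes a posterior consistent also make it computable?* Wang [W] formulates the estimation version as the "existence problem for polynomial-time estimation methods".

### Best previous results

**Sampling.** Langevin algorithms run in polynomial time under two hypotheses beyond those needed for consistency [NW, BN, N]. One is a stability estimate for the gradient of the forward map. The other is a *warm start* in a neighbourhood of the truth that shrinks with $n$. From a cold start, local MCMC can take exponential time [BMNW].

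**Warm starts.** These have been constructed for the Schrödinger equation [NW], Darcy flow [W] and parabolic initial value problems [J]; see also [KSV]. The constructions use interior observations and the form of the equation. I know of no general construction, and of none for the non-Abelian X-ray transform on a simple surface.

**Variational and Gaussian approximations.** Exact variational minimisers contract in nonlinear problems [ZJM], but finding them is a non-convex problem. Laplace approximations have been analysed under conditions on the log-posterior around its mode [Sp, KS].

**Coverage.** Bernstein–von Mises theorems for smooth functionals require solving an information equation [MNP2], which can fail for Darcy flow [NP]. Baek and Papagiannouli [BP] obtain conservative coverage for individual linear functionals without it.

### What is new

We show that the stability exponent decides the question. Above 1/2, both extra hypotheses can be removed for every smooth forward map (Theorems 1 and 2). At or below 1/2, no general efficient algorithm exists (Theorem 4). Theorem 3 justifies the linearisation proposed in [RS] in total variation and gives coverage in arbitrary seminorms, including uniform credible bands.

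Several ideas are borrowed. The exponent 1/2 appears as a sufficient condition for local convergence of deterministic iterations in [HQS]. Lattice initialisation is used for finite-dimensional unknowns in [AS, AAS, INN]. Our iteration is Bakushinskii's regularised Gauss–Newton method [Ba]. Absorbing a quadratic remainder by Hölder stability follows [SU], and the log-concave surrogate follows [NW].

## 2. Setting and results

For sequences put $\|\theta\|_s^2=\sum_j j^{2s}\theta_j^2$ and $\|\cdot\|=\|\cdot\|_0$. Let $P_J$ be the projection onto the first $J$ coordinates, with range $\mathbb R^J$; here $\mathbb R^\infty=\ell^2$. We observe $Z=(X_i,Y_i)_{i\le n}$, where

$$Y_i=G(\theta_0)(X_i)+\varepsilon_i,\qquad X_i\sim\mu,\quad \varepsilon_i\sim N(0,I_q),$$

and all $X_i,\varepsilon_i$ are independent. The map $G$ sends $\ell^2$ to the bounded measurable $\mathbb R^q$-valued functions, with the supremum norm. For functions, $\|\cdot\|_{L^2}$ is the $L^2(\mu)$ norm, and $\|\cdot\|_n$, $\langle\cdot,\cdot\rangle_n$ are the empirical norm and inner product.

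Fix $a>1$, $\kappa\ge0$, $\eta\in(0,1]$, $B>0$ and an increasing function $K$. Together with $q$, these are the *class constants*. Put

$$p=a+\kappa,\qquad m=\lceil n^{1/(2p+1)}\rceil,\qquad \delta=\sqrt{m/n},$$

so that $m^{-p}\le\delta\le Cm^{-p}$. Call $(G,\theta_0)$ *admissible* if $\|\theta_0\|_a\le B$ and the following hold for every $M>0$.

**(A1) Smoothness.** $G$ is $C^3$. On $\{\|\theta\|\le M\}$, the norms of $G,G',G''$ are at most $K(M)$, and that of $G'''$ is at most $K(M)m^a$.

**(A2) Forward bound.** $\|G(\theta)-G(\theta')\|_{L^2}\le K(M)\|\theta-\theta'\|_{-\kappa}$ for $\|\theta\|,\|\theta'\|\le M$.

**(A3) Stability.** $\|\theta-\theta_0\|\le K(M)\|G(\theta)-G(\theta_0)\|_{L^2}^\eta$ for $\|\theta\|_a\le M$.

The factor $m^a$ only weakens (A1); we allow it so that the threshold is exact. For $\kappa=0$, (A2) follows from (A1). In applications, $\|\cdot\|$ is a Sobolev norm dominating the supremum norm.

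Throughout, $(G,\theta_0)$ is admissible and $n$ is large. "With high probability" (w.h.p.) means with probability tending to one, uniformly over admissible pairs and over the choice of the dimensions $D,J$ below. Constants $C,c>0$ do not depend on these choices or on $n$.

### Prior and approximations

For $m\le D\le\infty$, the prior $\Pi_D$ is the standard rescaled Gaussian series:

$$\theta_j=m^{-1/2}j^{-a}\xi_j\quad(j\le D),\qquad \theta_j=0\quad(j>D),$$

with independent $\xi_j\sim N(0,1)$. The posterior is $\Pi_D^Z\propto e^{-\ell}\,\Pi_D$, where $\ell(\theta)=\frac n2\|Y-G(\theta)\|_n^2$.

Linearising at a point $\vartheta$ gives

$$L_\vartheta(\theta)=G(\vartheta)+G'(\vartheta)(\theta-\vartheta),\qquad \ell_\vartheta(\theta)=\tfrac n2\|Y-L_\vartheta(\theta)\|_n^2,$$

and the Gaussian posterior $\Gamma_{\vartheta,J}\propto e^{-\ell_\vartheta}\Pi_J$. Let $Q_{\vartheta,J}$ be the product of $\Gamma_{\vartheta,J}$ with the $\Pi_\infty$-law of $(\theta_j)_{j>J}$. This is Titsias's optimal variational posterior for the linearised model, with inducing variables $\theta_1,\dots,\theta_J$ [RS, §2.2]. Its mean is $S(\vartheta,\delta,J)$, where

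$$S(\vartheta,\lambda,J)=\operatorname*{argmin}_{\theta\in\mathbb R^J}\ \|Y-L_\vartheta(\theta)\|_n^2+\lambda^2\|\theta\|_a^2 .$$

### The algorithm

Fix small $\tau,\lambda_0>0$ depending only on the class constants. Fix a finite $\tau$-net, in the norm $\|\cdot\|$, of the compact ball $\{\|\theta\|_a\le B\}$, consisting of finitely supported points of that ball. The net does not depend on $n$.

1. Let $\vartheta_0$ minimise $\ell$ over the net.
2. Iterate $\vartheta_{t+1}=S(\vartheta_t,\lambda_t,m)$ and $\lambda_{t+1}=\max(\lambda_t^{\eta+1/2},\delta)$.
3. Stop after the first step with $\lambda_t=\delta$. Call the result $\hat\theta$, and put $Q_J=Q_{\hat\theta,J}$.

We count real arithmetic operations, random draws and *forward calls*. A forward call at $\theta\in\mathbb R^D$, $D<\infty$, returns the values $G(\theta)(X_i)$ and their gradients in $\mathbb R^D$.

**Theorem 1 (sparse variational inference).** Let $\eta>1/2$. The algorithm uses $O(\log\log n)$ forward calls and $O(nm^2\log\log n)$ operations. W.h.p., $\|\hat\theta-\theta_0\|\le C\delta^\eta$, and for every $J\ge m$,

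$$Q_J\big(\|\theta-\theta_0\|>C\delta^\eta\big)\le e^{-m}.$$

If $\|G(\theta)-G(\theta')\|_{L^2}\asymp\|\theta-\theta'\|_{-\kappa}$ and $a>\kappa$, then $\eta=a/p>1/2$. The rate is then the classical minimax rate $n^{-a/(2a+2\kappa+1)}$, with the same number of inducing variables as in [RS].

**Theorem 2 (sampling the exact posterior).** Let $\eta>1/2$, $m\le D<\infty$ and $\zeta\in(0,1)$. There is an algorithm, requiring no initial guess, whose cost is polynomial in $n$, $D$ and $\log(1/\zeta)$. W.h.p., the law of its output given $Z$ is within $\zeta+Ce^{-m}$ of $\Pi_D^Z$ in total variation.

For $D=\infty$ the same holds at cost polynomial in $n$ and $1/\zeta$. The algorithm then outputs finitely many coordinates, and the others follow the prior.

**Theorem 3 (Gaussian limit and coverage).** Suppose $\eta>\frac12+\frac1{4p}$, which is equivalent to $\delta^\eta=o(n^{-1/4})$. Let $J\ge n^b$ for a fixed $b>1/(2p-1)$.

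(a) W.h.p., $\|\Pi_\infty^Z-Q_J\|_{TV}\le n^{-c}$.

(b) Suppose also that $\|\theta_0\|_{a+1}\le B$, and fix $\gamma\in(0,1)$. Let $\mathsf s$ be any non-random continuous seminorm on $\ell^2$, possibly depending on $n$. Let $\bar\theta$ be the mean of $Q_J$. Choose $\hat r$ so that $\{\theta:\mathsf s(\theta-\bar\theta)\le\hat r\}$ has mass at least $1-\gamma$ under $Q_J$, or under $\Pi_\infty^Z$. Then

$$P\Big(\mathsf s(\theta_0-\bar\theta)\le\big(1+\tfrac1{\log n}\big)\hat r\Big)\ge1-\gamma-o(1).$$

**Theorem 4 (sharpness).**

(a) Let $\kappa\ge a$ and $\eta=a/p$, so that $\eta$ can be any number in $(0,1/2]$. For suitable $B,K$, every $n$, and every power of two $k\le m$, there is a finite family of admissible pairs with the following properties.

- Each map satisfies $\|G(\theta)-G(\theta')\|_{L^2}\asymp\|\theta-\theta'\|_{-\kappa}$ on all of $\ell^2$.
- Every randomised algorithm making at most $N$ forward calls has, on some member of the family, error at least $k^{-a}/2$ with probability at least $1-(N+1)e^{-k/8}$. This holds even if calls return all derivatives of $G$.

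Consequently, polynomially many calls cannot guarantee error below $c(\log n)^{-a}$, although the posterior contracts at rate $n^{-a/(2p+1)}$. Sampling the posterior to total variation $1/2$ requires $e^{cm}$ calls.

(b) Let $\eta<1/2$, $\kappa=0$, and let $a\ge2$ be an integer. For suitable $B,K$, consider admissible pairs in which $G$ is an explicitly given quadratic map. Unless NP = RP, no randomised polynomial-time Turing machine attains error $O(n^{-c})$ with probability $2/3$ uniformly over these pairs, for any $c>0$.

**Scope.** The algorithms use the class constants and are not adaptive. The size of the net is independent of $n$ and $D$, but can be exponentially large in those constants. Problems with only logarithmic stability are not covered.

## 3. Basic estimates

We use the following form of Gaussian concentration. If a centred Gaussian vector $\xi$ in a Hilbert space has covariance with trace at most $u$ and operator norm at most $v$, then

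$$P\big(\|\xi\|>\sqrt u+\sqrt{2vx}\big)\le e^{-x}.\tag{1}$$

Applying (A2) and (A3) to $\theta_0+j^{-a}e_j$, where $e_j$ is the $j$th unit vector, and letting $j\to\infty$ shows that $\eta\le a/p$. Hence $m^{-a}\le\delta^\eta$.

Define

$$\|h\|_R^2=\sum_j j^a(j\wedge m)^ah_j^2,\qquad \|h\|_\circ^2=\sum_j(1\vee j/m)^ah_j^2 .$$

Then $\|h\|\le\|h\|_\circ\le\|h\|_R\le\|h\|_a$. Writing $h^\perp=h-P_mh$, we have

$$\|P_mh\|_a\le\|h\|_R,\qquad \|h^\perp\|_\circ\le m^{-a}\|h\|_R,\qquad \|h^\perp\|_{-\kappa}\le\delta\|h\|_R.\tag{2}$$

In the $R$-norm, the prior covariance has eigenvalues $m^{-1}(1\wedge m/j)^a$. Their sum is bounded because $a>1$. So (1) gives

$$\Pi_D\big(\|\theta\|_R>C+\sqrt{2x}\big)\le e^{-xm}.\tag{3}$$

Put $A=G'(\theta_0)$. By (A2), $\|Ah\|_{L^2}\le C\|h\|_{-\kappa}$. Thus, if $j\ge m$ and $P_jh=0$,

$$\|Ah\|_{L^2}\le C\delta(m/j)^{a/2}\|h\|_R,\qquad \|h\|_R\le(m/j)^{a/2}\|h\|_a.\tag{4}$$

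**Lemma 1 (contraction, for any η).** There is $M_0$ such that, w.h.p., $\Pi_D^Z$ gives mass at least $1-e^{-m}$ to

$$\{\theta:\|\theta\|_R\le M_0,\ \|G(\theta)-G(\theta_0)\|_{L^2}\le M_0\delta\}.$$

On this set, $\|\theta-\theta_0\|\le C\delta^\eta$.

*Proof.* We use the standard contraction theorem [N, Theorem 1.3.2], with $n\delta^2=m$, in the following form. Suppose $G$ is uniformly bounded on $\Theta\cup\{\theta_0\}$, and

- $\Pi_D(\theta\in\Theta:\|G(\theta)-G(\theta_0)\|_{L^2}\le b_1\delta)\ge e^{-b_1m}$;
- $G(\Theta)$ is covered by $e^{b_1m}$ balls in $L^2$ of radius $b_2\delta$;
- $\Pi_D(\Theta^c)\le e^{-b_3m}$, with $b_3$ large enough in terms of $b_1$.

Then w.h.p. the posterior mass of $\{\theta\in\Theta:\|G(\theta)-G(\theta_0)\|_{L^2}\le C\delta\}$ is at least $1-e^{-m}$. The bounds depend only on the constants just listed.

Take $\Theta=\{\|\theta\|_R\le M'\}$ with $M'$ large. The third condition follows from (3).

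For the first, the event $\{|\xi_j|\le(j/m)^p\text{ for all }j\le m\}$ has probability at least $\prod_{j\le m}c(j/m)^p\ge e^{-Cm}$. On it, $\|P_m\theta\|_{-\kappa}\le\delta$ and $\|P_m\theta\|_R\le1$. Independently, $\|\theta^\perp\|_R\le C$ with probability at least $1/2$. By the Cameron–Martin formula, shifting this symmetric event by $P_m\theta_0$ multiplies its probability by at least $e^{-mB^2/2}$. Now apply (2) and (A2).

For the second, $P_m\Theta$ is an ellipsoid with semi-axes $M'j^{-p}$ in the norm $\|\cdot\|_{-\kappa}$. By comparing volumes, it is covered by $\prod_{j\le m}3(m/j)^p\le e^{Cm}$ balls of radius $M'm^{-p}$. Again apply (2) and (A2). The resulting $b_1$ does not depend on $M'$.

Finally, on the stated set $\|P_m\theta\|_a\le M_0$ and $\|G(P_m\theta)-G(\theta_0)\|_{L^2}\le C\delta$. So (A3) and (2) give $\|\theta-\theta_0\|\le C\delta^\eta+M_0m^{-a}\le C\delta^\eta$. ∎

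From here to the end of Section 5, assume $\eta>1/2$. For $\delta\le\lambda\le1$, define on $\{\|h\|_R<\infty\}$ the Hilbert norm

$$|h|_\lambda^2=\|Ah\|_{L^2}^2+\lambda^2\|h\|_R^2 .$$

**Lemma 2 (stability of the linearisation).** $\|h\|_\circ\le C\lambda^{\eta-1}|h|_\lambda$.

*Proof.* For $\|h\|_a\le1$, (A3) and Taylor's formula give

$$\|h\|\le C\|Ah\|_{L^2}^\eta+C\|h\|^{2\eta}.$$

Since $2\eta>1$, the last term is at most $\|h\|/2$ when $\|h\|_a$ equals a small enough constant. By homogeneity,

$$\|h\|\le C\|Ah\|_{L^2}^\eta\|h\|_a^{1-\eta}\qquad\text{whenever }\|h\|_a<\infty.$$

For general $h$, (2) gives $\|AP_mh\|_{L^2}\le C|h|_\lambda$ and $\|P_mh\|_a\le|h|_\lambda/\lambda$. Hence $\|P_mh\|\le C\lambda^{\eta-1}|h|_\lambda$. Also $\|h^\perp\|_\circ\le m^{-a}|h|_\lambda/\lambda\le\lambda^{\eta-1}|h|_\lambda$. ∎

So a perturbation with $|h|_\lambda\lesssim\lambda$ has quadratic remainder of order $\lambda^{2\eta}\ll\lambda$. This holds at every scale, from a fixed small constant down to $\delta$. The next lemma controls the noise and the design on all these scales.

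**Lemma 3.** Fix $M$. W.h.p., the following hold for all $h,k$ of finite $R$-norm and all $\theta$ with $\|\theta-\theta_0\|_R\le M$:

$$\big|\|Ah\|_n^2-\|Ah\|_{L^2}^2\big|\le\tfrac14|h|_\delta^2,\qquad |\langle\varepsilon,Ah\rangle_n|\le C\delta|h|_\delta,\tag{5}$$

$$|\langle\varepsilon,G''(\theta)[h,k]\rangle_n|\le C_M\,\delta\sqrt{\log n}\,\|h\|_\circ\|k\|_\circ.\tag{6}$$

*Proof.* Work in the Hilbert space with norm $|\cdot|_\delta$. Let $T_x$ be the positive operator with quadratic form $h\mapsto|Ah(x)|^2$. It has rank at most $q$, so (A1) and Lemma 2 give $\operatorname{tr}T_x\le C\delta^{2\eta-2}\le C/\delta$. With $T=ET_{X_1}$ and $T_n=n^{-1}\sum_iT_{X_i}$, independence gives

$$E\|T_n-T\|_{HS}^2+\operatorname{Var}(\operatorname{tr}T_n)\le\frac C{n\delta^2}=\frac Cm .$$

This proves the first part of (5).

We have $T\le I$. By (4) and the min–max principle, its $j$th eigenvalue is at most $C(1\wedge m/j)^a$. Hence, w.h.p., $\operatorname{tr}T_n\le Cm$ and $\|T_n\|\le2$. Given the design, the functional $h\mapsto\langle\varepsilon,Ah\rangle_n$ is a Gaussian vector with covariance $T_n/n$. So (1) with $x=m$ proves the second part.

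For (6), condition on the design. Consider the Gaussian process $\sqrt n\langle\varepsilon,G''(\theta)[h,k]\rangle_n$, indexed by the stated $\theta$ and by $\|h\|_\circ,\|k\|_\circ\le1$. By (A1), its variance is at most $C_M$, and its canonical metric is at most

$$C_M\big(m^a\|\theta-\theta'\|+\|h-h'\|+\|k-k'\|\big).$$

Each of the vectors $m^a(\theta-\theta_0)$, $h$, $k$ has norm at most $C_Mm^a$. Its tail beyond coordinate $j\ge m$ has norm at most $C_M(m/j)^{a/2}$. Truncating and covering a Euclidean ball therefore bounds the metric entropy at scale $u\le1$ by

$$C_M\,m\,u^{-2/a}\log(C_Mm^a/u).$$

Since $a>1$, Dudley's integral is at most $C_M\sqrt{m\log n}$. The Borell–TIS inequality gives (6). ∎

We now work on the events of Lemmas 1 and 3. The constant $M$ will be fixed after Lemma 5. The constants $C_1,M_1$ below do not depend on it.

## 4. Proofs of Theorems 1 and 2

**Lemma 4 (one step).** There is $C_1$ such that the following holds if $\lambda_0$ is small enough. Let $\delta\le\lambda\le\lambda_0$, $\|\vartheta-\theta_0\|_R\le M$ and $\|\vartheta-\theta_0\|_\circ\le\sqrt\lambda$. Then

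$$\tfrac12|h|_\lambda^2\le\|G'(\vartheta)h\|_n^2+\lambda^2\|h\|_R^2\le2|h|_\lambda^2,\tag{7}$$

and $|S(\vartheta,\lambda,J)-\theta_0|_\lambda\le C_1\lambda$ for all $m\le J\le\infty$.

*Proof.* By (A1) and Lemma 2,

$$\|(G'(\vartheta)-A)h\|_\infty\le C\sqrt\lambda\,\|h\|\le C\lambda^{\eta-1/2}|h|_\lambda.$$

Together with (5), this gives (7).

Integrating (6) along the segment from $\theta_0$ to $\vartheta$ gives

$$|\langle\varepsilon,G'(\vartheta)h\rangle_n|\le\big(C\delta+C_M\delta\sqrt{\log n}\,\lambda^{\eta-1/2}\big)|h|_\lambda\le C\lambda|h|_\lambda .$$

The last step holds for large $n$ because $\delta\lambda^{\eta-3/2}\le\delta^{\eta-1/2}$.

The remainder $r=G(\theta_0)-L_\vartheta(\theta_0)$ satisfies $\|r\|_\infty\le C\lambda$. In terms of $h=\theta-\theta_0$, the objective defining $S$ is, up to an additive constant,

$$\Phi(h)=\|G'(\vartheta)h\|_n^2-2\langle\varepsilon+r,G'(\vartheta)h\rangle_n+\lambda^2\|\theta_0+h\|_a^2 .$$

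Since $\|\theta_0+h\|_a^2\ge\frac12\|h\|_R^2-B^2$,

$$\Phi(h)\ge\tfrac14|h|_\lambda^2-C\lambda|h|_\lambda-B^2\lambda^2.$$

At the feasible point $\theta=P_m\theta_0$ we have $|h|_\lambda\le C\lambda$ by (2), and hence $\Phi(h)\le C\lambda^2$. Comparing the minimiser with this point proves the lemma. ∎

**Convergence of the algorithm.** Assume $M\ge\max(2B,C_1)$. At each net point $\vartheta$, the variable $\|Y-G(\vartheta)\|_n^2$ has mean $q+\|G(\vartheta)-G(\theta_0)\|_{L^2}^2$ and variance $O(1/n)$. The net is finite and contains a point within $\tau$ of $\theta_0$. So w.h.p. $\|G(\vartheta_0)-G(\theta_0)\|_{L^2}\le C\tau$. By (A3) and (2),

$$\|\vartheta_0-\theta_0\|_\circ\le C\tau^\eta+2Bm^{-a}\le\sqrt{\lambda_0},$$

once $\tau$ is small in terms of $\lambda_0$. Also $\|\vartheta_0-\theta_0\|_R\le2B$. Thus $(\vartheta_0,\lambda_0)$ satisfies the hypotheses of Lemma 4.

Suppose $(\vartheta_t,\lambda_t)$ satisfies them. Then $\|\vartheta_{t+1}-\theta_0\|_R\le C_1$, and by Lemma 2,

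$$\|\vartheta_{t+1}-\theta_0\|_\circ\le CC_1\lambda_t^\eta\le\lambda_t^{(\eta+1/2)/2}\le\sqrt{\lambda_{t+1}},$$

provided $\lambda_0$ is small. By induction the hypotheses hold at every step, and so

$$|\hat\theta-\theta_0|_\delta\le C_1\delta.\tag{8}$$

Define the convex sets $E_M=\{\theta:|\theta-\theta_0|_\delta\le M\delta\}$. On $E_M$,

$$\|\theta-\theta_0\|_R\le M,\qquad \|\theta-\theta_0\|_\circ\le CM\delta^\eta\le\sqrt\delta.\tag{9}$$

So Lemma 4 applies with $\lambda=\delta$ at every point of $E_M$.

**Lemma 5.** There is $M_1\ge\max(2B,C_1)$ such that $\Pi_D^Z(E_{M_1}^c)\le e^{-m}$, and such that $\Gamma_{\vartheta,J}(E_{M_1}^c)$ and $Q_{\vartheta,J}(E_{M_1}^c)$ are at most $e^{-2m}$ for $\vartheta\in\{\theta_0,\hat\theta\}$ and $m\le J\le\infty$.

*Proof.* On the set in Lemma 1, Taylor's formula gives $\|A(\theta-\theta_0)\|_{L^2}\le M_0\delta+C\delta^{2\eta}\le C\delta$. This proves the first claim.

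The mean of $\Gamma_{\vartheta,J}$ lies in $E_{C_1}$ by Lemma 4. By (7), its squared Cameron–Martin norm satisfies

$$H_\vartheta(h):=n\|G'(\vartheta)h\|_n^2+m\|h\|_a^2\ge\tfrac n2|h|_\delta^2.\tag{10}$$

If $j\ge m$ and $P_jh=0$, then (4) gives $n|h|_\delta^2\le C(m/j)^aH_\vartheta(h)$. By min–max, the covariance in the norm $|\cdot|_\delta$ has $j$th eigenvalue at most $Cn^{-1}(1\wedge m/j)^a$. Its trace is therefore at most $C\delta^2$. Apply (1) with $x=3m$.

The additional coordinates under $Q_{\vartheta,J}$ satisfy $|\theta-P_J\theta|_\delta\le C\delta\|\theta-P_J\theta\|_R$, and (3) controls them. ∎

From now on $M=10M_1$.

**Proof of Theorem 1.** The error bounds follow from (8), (9) and Lemma 5. Since $\lambda_t=\max(\lambda_0^{(\eta+1/2)^t},\delta)$, there are $O(\log\log n)$ steps. Each is a ridge regression with $m$ unknowns and costs $O(nm^2)$. The net search uses $O(1)$ forward calls. ∎

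Put $\omega=\delta^{2\eta-1}\sqrt{\log n}$, which tends to zero, and $W_\vartheta=\ell-\ell_\vartheta$.

**Lemma 6.** For $\theta,\vartheta\in E_M$, with derivatives measured in the norm $|\cdot|_\delta$,

$$\|W_\vartheta^{(i)}(\theta)\|\le Cn\omega\,\delta^{2-i},\qquad i=0,1,2.$$

*Proof.* Differentiating twice,

$$\begin{aligned}n^{-1}W_\vartheta''(\theta)[h,k]={}&\langle G'(\theta)h,G'(\theta)k\rangle_n-\langle G'(\vartheta)h,G'(\vartheta)k\rangle_n\\&+\langle G(\theta)-G(\theta_0)-\varepsilon,\ G''(\theta)[h,k]\rangle_n.\end{aligned}$$

By (7), $\|G'(\cdot)h\|_n\le\sqrt2|h|_\delta$ on $E_M$. By (9) and Lemma 2, $\|(G'(\theta)-G'(\vartheta))h\|_\infty\le C\delta^{2\eta-1}|h|_\delta$. So the first line is at most $C\omega|h|_\delta|k|_\delta$ in absolute value.

Integrating the bound on $G'$ gives $\|G(\theta)-G(\theta_0)\|_n\le C\delta$. By (A1), (6) and Lemma 2, the second line is bounded by

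$$C\delta\sqrt{\log n}\,\|h\|_\circ\|k\|_\circ\le C\omega|h|_\delta|k|_\delta.$$

This proves the case $i=2$. Both $W_\vartheta$ and $W_\vartheta'$ vanish at $\vartheta$, so integrating along the segment from $\vartheta$ to $\theta$ proves the other cases. ∎

**Proof of Theorem 2.** First let $D<\infty$. Choose a $C^2$ piecewise polynomial $\chi_0:[0,\infty)\to[0,1]$, equal to one on $[0,1]$ and to zero on $[4,\infty)$. On $\mathbb R^D$, define the computable functions

$$\chi(\theta)=\chi_0\left(\frac{\|G'(\hat\theta)(\theta-\hat\theta)\|_n^2+\delta^2\|\theta-\hat\theta\|_R^2}{9M_1^2\delta^2}\right),\qquad U=\ell_{\hat\theta}+\tfrac m2\|\cdot\|_a^2+\chi W_{\hat\theta}.$$

By (7) and (8), $\chi=1$ on $E_{M_1}$, the support of $\chi$ lies in the interior of $E_M$, and $\|\chi^{(i)}\|\le C\delta^{-i}$ for $i\le2$. Lemma 6 and (10) then give, everywhere on $\mathbb R^D$,

$$|\chi W_{\hat\theta}|\le C\omega m,\qquad (1-C\omega)H_{\hat\theta}\le U''\le(1+C\omega)H_{\hat\theta}.\tag{11}$$

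Let $\tilde\Pi$ have density proportional to $e^{-U}$, so that $\tilde\Pi\propto e^{-\chi W_{\hat\theta}}\Gamma_{\hat\theta,D}$. By Lemma 5,

$$\tilde\Pi(E_{M_1}^c)\le e^{-2m+2C\omega m}\le e^{-m}.$$

The measures $\tilde\Pi$ and $\Pi_D^Z$ have the same conditional law on $E_{M_1}$. Hence $\|\tilde\Pi-\Pi_D^Z\|_{TV}\le2e^{-m}$.

Use a Cholesky factorisation to pass to coordinates in which $H_{\hat\theta}$ is the identity. Then $\frac12I\le U''\le2I$. For such a potential, with minimiser $x^*$, the Metropolis-adjusted Langevin algorithm started from $N(x^*,I/2)$ reaches total variation error $\zeta/2$ in a number of steps polynomial in $D$ and $\log(1/\zeta)$ [DCWY].

At the mean of $\Gamma_{\hat\theta,D}$ we have $|\nabla U|\le C\omega\sqrt m$ in these coordinates. Gradient descent from there finds $x^*$ to accuracy $\zeta/4$ in $O(\log(n/\zeta))$ steps. Using this approximation changes the initial law by at most $\zeta/2$ in total variation. This proves the claim for finite $D$.

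For the untruncated prior, compare $\Pi_\infty^Z$ with the measure proportional to $e^{-\ell(P_D\theta)}\Pi_\infty(d\theta)$. The latter is the product of $\Pi_D^Z$ and the prior tail. By Lemma 1 and (3), both measures give mass at least $1-2e^{-m}$ to a ball $\{\|\theta\|_R\le C\}$. W.h.p. $\|\varepsilon\|_n\le C$, so on this ball

$$|\ell(\theta)-\ell(P_D\theta)|\le Cn\|\theta-P_D\theta\|\le CnD^{-a/2}.$$

Their distance is therefore at most $CnD^{-a/2}+4e^{-m}$. Apply the finite case with $D\ge m$ of order $m+(n/\zeta)^{2/a}$ and accuracy $\zeta/2$. ∎

## 5. Proof of Theorem 3

**(a)** By the hypothesis on $\eta$,

$$\omega\sqrt m=\delta^{2\eta}\sqrt{n\log n}\le n^{-c}.$$

We first record a comparison. Let $\Gamma=\Gamma_{\theta_0,J'}$ with $m\le J'\le\infty$, let $E=E_{M_1}$, and let $\nu\propto e^{-F}\Gamma$. Suppose $F$ is $\sqrt nL$-Lipschitz on $E$ for $|\cdot|_\delta$. Then

$$\|\nu-\Gamma\|_{TV}\le\nu(E^c)+\Gamma(E^c)+CL.\tag{12}$$

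To see this, extend $F|_E$ to a function $\tilde F$ with the same Lipschitz constant, and put $\tilde\nu\propto e^{-\tilde F}\Gamma$. By (10), $\tilde F$ is $\sqrt2L$-Lipschitz in the Cameron–Martin norm. Gaussian concentration gives

$$KL(\Gamma\|\tilde\nu)=\log E_\Gamma\, e^{-(\tilde F-E_\Gamma\tilde F)}\le L^2.$$

By Pinsker's inequality, $\|\tilde\nu-\Gamma\|_{TV}\le L$. Since $\nu$ and $\tilde\nu$ have the same conditional law on $E$, (12) follows.

Apply (12) twice: with $J'=\infty$ and $F=W_{\theta_0}$, and with $J'=J$ and $F=W_{\theta_0}-W_{\hat\theta}$. Lemma 6 gives $L=C\omega\sqrt m$ in both cases. By Lemma 5,

$$\|\Pi_\infty^Z-\Gamma_{\theta_0,\infty}\|_{TV}+\|Q_J-Q_{\theta_0,J}\|_{TV}\le n^{-c}.\tag{13}$$

It remains to compare $Q_{\theta_0,J}$ with $\Gamma_{\theta_0,\infty}$. This is a linear problem, and we argue as in [BRW, NSZ]. Write $\mathbf A\theta=(A\theta(X_i))_i\in\mathbb R^{nq}$ and $y=\mathbf A\theta_0+\varepsilon$. Let $V$ and $\Delta$ be the $\Pi_\infty$-covariances of $\mathbf AP_J\theta$ and $\mathbf A(I-P_J)\theta$. Put $\Xi=(I+V)^{-1}-(I+V+\Delta)^{-1}$. Titsias's formula [T] reads

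$$2KL(Q_{\theta_0,J}\|\Gamma_{\theta_0,\infty})=y^T\Xi y+\log\frac{\det(I+V)}{\det(I+V+\Delta)}+\operatorname{tr}\Delta.$$

The logarithm is nonpositive. Also $0\le\Xi\le I$ and $\Xi\le(I+V)^{-1}\Delta(I+V)^{-1}$. Split $y$ into three parts.

- We have $\mathbf AP_J\theta_0=V^{1/2}w$ with $|w|^2\le mB^2$. Its $\Xi$-form is at most $mB^2\operatorname{tr}\Delta$.
- The $\Xi$-form of $\mathbf A(I-P_J)\theta_0$ has expectation at most $CnJ^{-2p}$.
- The $\Xi$-form of $\varepsilon$ has expectation at most $E\operatorname{tr}\Delta$.

Finally,

$$E\operatorname{tr}\Delta=\frac nm\sum_{j>J}j^{-2a}\|Ae_j\|_{L^2}^2\le C\frac nmJ^{1-2p}.$$

So the expected divergence is at most $CnJ^{1-2p}\le n^{-c}$. Markov's and Pinsker's inequalities, together with (13), prove (a).

**(b)** The argument extends the undersmoothing principle of [KVZ]. Write $\Gamma=\Gamma_{\theta_0,\infty}=N(\theta^*,\Sigma)$ and $H=H_{\theta_0}$, and use $H(\cdot,\cdot)$ for the associated bilinear form. Both $\Sigma$ and $H$ depend only on the design. The normal equations are

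$$H(\theta^*-\theta_0,h)=n\langle\varepsilon,Ah\rangle_n-m\langle\theta_0,h\rangle_a.$$

Thus $\theta^*-\theta_0=z+\beta$, corresponding to the two terms on the right. Given the design, $z$ is centred Gaussian. Its covariance is at most $\Sigma$, because $\operatorname{Var}H(z,h)=n\|Ah\|_n^2\le H(h)$.

To bound the bias $\beta$, let $H(h)\le1$. Then $\|h\|_a\le m^{-1/2}$, and $\|h\|\le C\delta^\eta m^{-1/2}$ by (10) and Lemma 2. By interpolation,

$$m|\langle\theta_0,h\rangle_a|\le mB\|h\|_{a-1}\le mB\|h\|^{1/a}\|h\|_a^{1-1/a}\le C\sqrt m\,\delta^{\eta/a}\le Cm^{1/2-\eta}.$$

So there is a deterministic $t_n=n^{-c}$ such that, w.h.p., $H(\beta)^{1/2}\le t_n$ and both $Q_J$ and $\Pi_\infty^Z$ are within $t_n$ of $\Gamma$ in total variation.

Let $\sigma=\sup\{\mathsf s(h):H(h)\le1\}$. By Hahn–Banach, $\mathsf s$ is the supremum of the linear functionals $f$ with $|f|\le\mathsf s$, and $\sigma$ is the supremum of their standard deviations under $\Gamma$. For nonzero $f$, the half-space $\{f\le f(\bar\theta)\}$ has $Q_J$-mass $1/2$, so its $\Gamma$-mass is within $t_n$ of $1/2$. Hence $|f(\bar\theta-\theta^*)|\le Ct_n\sigma$, and

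$$\mathsf s(\bar\theta-\theta^*)+\mathsf s(\beta)\le Ct_n\sigma.\tag{14}$$

Let $r$ be the $(1-\gamma-t_n)$-quantile of $\mathsf s(\xi)$ for $\xi\sim N(0,\Sigma)$. It depends only on the design. Comparing with one functional $f$ gives $r\ge c_\gamma\sigma$. The credible ball has $\Gamma$-mass at least $1-\gamma-t_n$, so (14) gives $\hat r\ge(1-C_\gamma t_n)r$.

By Anderson's inequality, $\mathsf s(z)\le r$ with conditional probability at least $1-\gamma-t_n$. When this and (14) hold,

$$\mathsf s(\bar\theta-\theta_0)\le(1+C_\gamma t_n)r\le(1+1/\log n)\hat r.\qquad∎$$

## 6. Proof of Theorem 4

Take $q=1$ and $\mu$ uniform on $[0,1]$.

**(a)** Let $g_j$, $2^l\le j<2^{l+1}$, be the normalised Haar wavelets of level $l\ge0$. Put

$$T\theta=\sum_{l\ge0}2^{-l\kappa}\sum_{2^l\le j<2^{l+1}}\theta_jg_j.$$

Then $\int T\theta=0$ and $\|T\theta\|_{L^2}\asymp\|\theta\|_{-\kappa}$. Also $\|T\theta\|_\infty\le C\|\theta\|$, since $\kappa>1/2$.

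Let $P$ project onto the coordinates $k\le j<2k$, and let $\rho=k^{-a}$. The Gilbert–Varshamov bound gives a set $\mathcal V\subset\{\pm\rho k^{-1/2}\}^k$ in these coordinates, with $|\mathcal V|\ge e^{k/8}$ and pairwise distances at least $\rho$. Each $v\in\mathcal V$ satisfies $\|v\|_a\le2^a$ and $\|Tv\|_\infty=\rho k^{-\kappa}$.

Fix a smooth $\psi$ with $\psi(0)=1$ and $\psi=0$ on $[1/16,\infty)$. Define

$$\psi_v(\theta)=\psi\big(\|P\theta-v\|^2/\rho^2\big),\qquad G_v(\theta)=T\theta+\psi_v(\theta)\,\big(\rho k^{-\kappa}\mathbf 1-Tv\big).$$

The family consists of the pairs $(G_v,v)$.

*Admissibility.* The $i$th derivative of the nonlinear term has norm at most $C\rho^{1-i}k^{-\kappa}$. Since $\kappa\ge a$, this is bounded for $i\le2$ and is at most $Cm^a$ for $i=3$. This proves (A1). The increments of the nonlinear term are at most $Ck^{-\kappa}\|P(\theta-\theta')\|$, which proves (A2).

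Let $\Delta=G_v(\theta)-G_v(\theta')$. Then $\int\Delta=\rho k^{-\kappa}(\psi_v(\theta)-\psi_v(\theta'))$, so

$$T(\theta-\theta')=\Delta-\Big(\int\Delta\Big)\Big(\mathbf 1-\frac{Tv}{\rho k^{-\kappa}}\Big).$$

Thus $\|T(\theta-\theta')\|_{L^2}\le3\|\Delta\|_{L^2}$, which gives the two-sided bound. The interpolation inequality $\|h\|\le\|h\|_{-\kappa}^{a/p}\|h\|_a^{\kappa/p}$ then gives (A3).

*Hardness.* Since $G_v(v)=\rho k^{-\kappa}\mathbf 1$, the law of the data does not depend on $v$. Draw $v$ uniformly from $\mathcal V$, independently of the data and of the algorithm's randomness. Run the algorithm, answering its calls with the map $T$.

Each of its $N$ query points, and its output, satisfies $\|P\theta-v\|<\rho/2$ for at most one $v\in\mathcal V$. So with probability at least $1-(N+1)e^{-k/8}$, none does so for the chosen $v$. In that case $G_v=T$ near every query point. The run with $G_v$ is then identical, and its error is at least $\rho/2$. Averaging over $v$ proves the stated bound.

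For polynomial $N$, take $k\asymp\log n$ with a large enough constant. For sampling, Lemma 1 shows that the posterior concentrates within $C\delta^\eta\le C'm^{-a}$ of $v$. Choose $k\asymp m$ with $k^{-a}/2>C'm^{-a}$. A sampler with total variation error $1/2$ has error below $k^{-a}/2$ with probability at least $1/2-o(1)$. This forces $N\ge e^{cm}$.

**(b)** By Valiant and Vazirani [VV], NP = RP if the satisfying assignment of a uniquely satisfiable circuit can be found in randomised polynomial time. Take such a circuit, built from NAND gates, with $k$ wires and satisfying wire values $x^*\in\{0,1\}^k$.

Let $F=(F_i)$ consist of the following polynomials, at most $2k$ in all:

- $x_i(1-x_i)$ for each wire;
- $x_l+x_ix_j-1$ for each gate with inputs $i,j$ and output $l$;
- $x_{\rm out}-1$.

We claim that

$$|x-x^*|\le C\sqrt k\,|F(x)|\qquad\text{for all }x\in\mathbb R^k.\tag{15}$$

Let $z\in\{0,1\}^k$ be nearest to $x$. The wire polynomials give $|x-z|\le2|F(x)|$, which proves (15) if $z=x^*$. Otherwise $|F_i(z)|\ge1$ for some $i$. Each $F_i$ is Lipschitz near $z$ with a universal constant, so $|F(x)|\ge c$. Then $|x-x^*|\le2|F(x)|+\sqrt k$ gives (15).

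Put $\kappa'=a(1-\eta)/\eta>a$, and choose an integer $t\ge1$ with $a+3/t\le\kappa'$. Set

$$N=k^t,\qquad\rho=N^{-a}/k,\qquad x(\theta)=\rho^{-1}(\theta_{N+1},\dots,\theta_{N+k}).$$

With $w_j$ the Walsh functions, define

$$G(\theta)=\sum_{j\notin(N,N+k]}j^{-a}\theta_jw_{2j}+\frac{\rho^2}k\sum_iF_i(x(\theta))\,w_{2i+1}.$$

Each $\rho^2F_i(x(\theta))$ has degree at most two, involves at most three coordinates, and has coefficients bounded by one. So (A1) and (A2) hold with constants independent of the circuit.

Let $\theta_0$ equal $\rho x^*$ on the block $(N,N+k]$ and zero elsewhere. Then $\|\theta_0\|_a\le2^a$ and $G(\theta_0)=0$. By (15), the second sum in $G$ has $L^2$ norm at least $ck^{-5/2}N^{-a}$ times the Euclidean norm of $\theta-\theta_0$ on the block. By orthogonality,

$$\|G(\theta)-G(\theta_0)\|_{L^2}\ge c\|\theta-\theta_0\|_{-\kappa'}.$$

Interpolation gives (A3), again with uniform constants.

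The data are pure noise, so they can be simulated to any polynomial number of bits without knowing $x^*$. An estimator with error $O(n^{-c})$ has error below $\rho/2$ for some $n$ polynomial in $k$. Rounding its output recovers $x^*$. ∎

## 7. Applications

Let $\phi_j$ be the orthonormal Dirichlet eigenfunctions of a smooth bounded domain, or compact manifold with boundary, of dimension $d$. For matrix fields, take them componentwise. The norm $\|F\|_{\tilde H^t}^2=\sum_j j^{2t/d}\langle F,\phi_j\rangle^2$ dominates the Sobolev $H^t$ norm.

Fix an integer $\alpha$ and a number $s$ slightly larger than $d/2$. Parametrise

$$F_\theta=\sum_jj^{-s/d}\theta_j\phi_j,\qquad a=(\alpha-s)/d,\qquad\kappa=s/d.$$

Then $\|\theta\|_a=\|F_\theta\|_{\tilde H^\alpha}$ and $\|\theta\|_{-\kappa}=\|F_\theta\|_{L^2}$. The norm $\|\theta\|$ dominates a Hölder norm $\|F_\theta\|_{C^\beta}$ with $\beta\in(0,1)$. The prior on $F$ is the usual rescaled $\alpha$-regular Gaussian series, and $p=\alpha/d$.

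By interpolation, an $L^2$ stability estimate of exponent $\eta_0$ on $\tilde H^\alpha$-balls gives (A3) with

$$\eta=\eta_0(1-s/\alpha).\tag{16}$$

So whenever $\eta_0\to1$ as $\alpha\to\infty$, the conditions on $\eta$ in Theorems 1–3 hold for all large $\alpha$.

**Non-Abelian X-ray transform.** On a simple surface, let $F$ take values in $\mathfrak{so}(r)$. Along each maximal geodesic, solve $\dot U+FU=0$ with $U=I$ at the exit point. The datum $C_F$ is the value of $U$ at the entry point. Put $G(\theta)=C_{F_\theta}$, with $\mu$ uniform on the influx boundary.

The Dyson series shows that $F\mapsto C_F$ is entire for the supremum norms, with derivatives bounded on bounded sets. This gives (A1). By [MNP, Theorem 2.2 and Corollary 2.3],

$$\|C_F-C_{F'}\|_{H^k}\le C\|F-F'\|_{H^k},\qquad\|F-F'\|_{L^2}\le C\|C_F-C_{F'}\|_{H^1},$$

on bounded sets of $C^k$ and $C^1$ respectively. The case $k=0$ is (A2). Since $H^\alpha\subset C^{\alpha-2}$, interpolation with $k=\alpha-2$ gives $\eta_0=(\alpha-3)/(\alpha-2)$.

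**Darcy flow.** Let $f=1+e^{F_\theta}$. Let $G(\theta)=u_f$ solve $\nabla\cdot(f\nabla u)=g$ with zero boundary values, where $g$ is smooth and strictly positive on the closed domain. Take $\mu$ uniform.

By Schauder theory [GT, Theorems 8.33–8.34], the zero-boundary solution of $\nabla\cdot(f\nabla v)=\nabla\cdot w$ satisfies $\|v\|_{C^{1,\beta}}\le C\|w\|_{C^\beta}$, uniformly over $f\ge1$ in bounded sets of $C^\beta$. A Neumann series then shows that $f\mapsto u_f\in C^{1,\beta}$ is analytic, with derivatives bounded on such sets. This gives (A1).

The energy estimate $\|u_f-u_{f'}\|_{H^1}\le C\|(f-f')\nabla u_{f'}\|_{L^2}$ gives (A2). For $\alpha>d/2+1$, and conductivities in a bounded set of $H^\alpha$ with equal boundary values,

$$\|u_f\|_{H^{\alpha+1}}\le C,\qquad\|f-f'\|_{L^2}\le C\|u_f-u_{f'}\|_{H^2};$$

see [NGW] and [N, §2.1]. Hence $\eta_0=(\alpha-1)/(\alpha+1)$.

Substituting into (16) proves the following.

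**Corollary.** For a true field in $\tilde H^\alpha$, the results apply in these ranges.

| Model | Theorems 1 and 2 | Theorem 3(a) |
|---|---|---|
| Non-Abelian X-ray transform, any simple surface | $\alpha\ge5$ | $\alpha\ge6$ |
| Darcy flow, $d=2$ | $\alpha\ge5$ | $\alpha\ge6$ |
| Darcy flow, $d=3$ | $\alpha\ge6$ | $\alpha\ge8$ |

For Darcy flow in any dimension, they apply for all large $\alpha$. In the range of Theorem 3(a), if the true field lies in $\tilde H^{\alpha+d}$, then Theorem 3(b) gives asymptotically valid pointwise intervals and uniform credible bands.

For comparison, the X-ray sampling guarantee of [BN] is for the disc and assumes a warm start. Earlier Darcy sampling guarantees require $\alpha\ge22$ and $d\le3$, as reported in [W, §1.2]. For Darcy point estimation alone, the equation-specific estimator of [W] needs less smoothness and has a slightly better rate than ours.
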